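\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[T1]{fontenc}
\usepackage[hmargin=2.2cm,vmargin=3cm]{geometry}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\renewcommand\Re{\operatorname{Re}}
\newcommand\supp{\operatorname{supp}}
\newcommand\diag{\operatorname{diag}}
\newcommand\GL{\mathrm{GL}}
\newcommand\SL{\mathrm{SL}}
\newcommand\SO{\mathrm{SO}}
\newcommand\Sp{\mathrm{Sp}}
\newcommand\tp{\mathrm{top}}
\newcommand\C{\mathbb{C}}
\newcommand\F{\mathbb{F}}
\newcommand\Z{\mathbb{Z}}
\newcommand\OO{\mathcal{O}}

\title[A uniform growth gap]{A uniform growth gap for discrete subgroups of classical groups over nonarchimedean fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

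\begin{document}

\begin{abstract}
Let $F$ be a nonarchimedean local field of any characteristic.
We show that a Zariski dense discrete subgroup of $\SL_d(F)$ is either a lattice or has growth exponent at most $\frac34+\frac3{4d}$ times that of a lattice.
Property (T) only gives the factor $1-\frac1{2d-2}$.
A similar bound holds for split symplectic and orthogonal groups in characteristic different from $2$.
The proof shows that a spherical representation of low rank in the spectrum of the quotient forces the quotient to have finite volume.
\end{abstract}

\maketitle

\section{\textbf{Introduction}}

In 1990, Corlette \cite{corlette} found a gap in the set of critical exponents of discrete subgroups of $\Sp(n,1)$, $n\ge2$.
Lattices have exponent $4n+2$, and all other discrete subgroups have exponent at most $4n$.
Leuzinger \cite{leuzinger} and Quint \cite{quint} later obtained such a gap for simple groups of higher rank (see also \cite{lee-oh}).
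These results come from property (T), that is, from the uniform decay of matrix coefficients of unitary representations without invariant vectors.
This decay is also available over nonarchimedean fields \cite{oh,tadic}.
If we normalize the growth exponent $\delta(\Gamma)$ so that lattices have exponent $1$, it gives
\begin{equation}
\label{eq:T}
 \delta(\Gamma)\le 1-\frac1{2d-2}
\end{equation}
for every discrete subgroup $\Gamma$ of infinite covolume in $\SL_d$, $d\ge3$.

The gap in \eqref{eq:T} tends to zero with the rank.
For arbitrary discrete subgroups this is unavoidable, since a lattice in $\SL_{d-1}$ has exponent at least $1-\frac1{d-1}$ in $\SL_d$.
The problem is to decide whether \emph{Zariski dense} subgroups satisfy a gap which is independent of the rank.
General bounds for matrix coefficients cannot answer this.
They have to allow for the representations of low rank in the sense of Howe \cite{howe} and J.-S.~Li \cite{li}, whose matrix coefficients decay very slowly.

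In this paper we prove such a uniform gap for the split classical groups over nonarchimedean local fields.
The main point is that a spherical representation of low rank cannot occur in $L^2(\Gamma\backslash G)$, even weakly, when $\Gamma$ is Zariski dense and is not a lattice.

\subsection{The growth gap}

Let $F$ be a nonarchimedean local field with ring of integers $\OO$.
Let $d\ge5$ and let $G$ be one of the split groups
\[
 \SL_d(F),\qquad \Sp_d(F),\qquad \SO_d(F).
\]
In the last two cases we assume that the characteristic of $F$ is not $2$.
There is no condition on the residue characteristic.
Put $K=G\cap\GL_d(\OO)$, and let
\[
 \deg g=\#(KgK/K)
\]
be the degree of the Hecke operator attached to $g\in G$.
For a discrete subgroup $\Gamma$ of $G$, we define
\[
 \delta(\Gamma)=\inf\Big\{s>0 \Bigm| \sum_{\gamma\in\Gamma}(\deg\gamma)^{-s}<\infty\Big\}.
\]
We always have $\delta(\Gamma)\le1$, with equality for lattices.
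The critical exponent of $\Gamma$ for the Euclidean metric on the Bruhat--Tits building is at most $\delta(\Gamma)$ times the volume entropy of the building.
Put
\[
 \eta=
 \begin{cases}
  3/(4d) & \text{if $G=\SL_d(F)$;}\\
  5/d & \text{otherwise.}
 \end{cases}
\]

\begin{thm}
\label{t:growth}
Let $\Gamma$ be a Zariski dense discrete subgroup of $G$ which is not a lattice.
Then
\[
 \delta(\Gamma)\le\frac34+\eta.
\]
\end{thm}

The group $\Gamma$ need not be finitely generated or torsion-free.
For $\SL_d$, the theorem improves on \eqref{eq:T} for all $d\ge6$.

\begin{rem}
We do not claim that the constant $\frac34$ is optimal, but in general it cannot be replaced by anything less than $\frac12$.
Indeed, suppose that $F$ has a closed subfield $F_0$ with $[F:F_0]=2$, as is always the case in positive characteristic.
A lattice in $\SL_d(F_0)$ is a Zariski dense discrete subgroup of $\SL_d(F)$.
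Its exponent there is $\frac12$, because the degree over $F$ is comparable to the square of the degree over $F_0$.
\end{rem}

\subsection{The spectral gap}

Let $\pi$ be the representation of $G$ on $L^2(\Gamma\backslash G)$ by right translation.
Theorem \ref{t:growth} is a consequence of the following bound.

\begin{thm}
\label{t:decay}
Let $\Gamma$ be a Zariski dense discrete subgroup of $G$ which is not a lattice.
For every $\epsilon>0$ there is a constant $C$, depending only on $G$ and $\epsilon$, such that
\[
 |\langle\pi(g)f,h\rangle|\le C(\deg g)^{-\frac14+\eta+\epsilon}\|f\|\|h\|
\]
for all $g\in G$ and all $K$-invariant $f,h\in L^2(\Gamma\backslash G)$.
\end{thm}

For $\SL_d$, these matrix coefficients therefore lie in $L^p(G)$ for all $p>4d/(d-3)$, whereas property (T) gives $p>2d-2$.

\subsection{Two applications}

Nori asked when a Zariski dense discrete subgroup which contains a lattice of a smaller semisimple group must itself be a lattice.
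Chatterji--Venkataramana \cite{cv} studied this question for real groups.
Over nonarchimedean fields, Theorem \ref{t:growth} answers it for large blocks, whether or not the given lattice is cocompact.

\begin{cor}
\label{c:nori}
Let $\frac34d+1\le e\le d$, and regard $\SL_e(F)$ as the upper left block of $\SL_d(F)$.
A Zariski dense discrete subgroup of $\SL_d(F)$ which contains a lattice of $\SL_e(F)$ is a lattice.
\end{cor}

The second application concerns thin groups over function fields.
The exponent below should be compared with the exponent $d^2-d$ for the full group $\SL_d(\F_q[x])$.

\begin{cor}
\label{c:thin}
Let $\Gamma$ be a Zariski dense subgroup of infinite index in $\SL_d(\F_q[x])$.
For every $\epsilon>0$, the number of elements of $\Gamma$ whose entries have degree at most $D$ is
\[
 O\big(q^{(\frac34(d^2-1)+\epsilon)D}\big).
\]
\end{cor}

\subsection{Idea of the proof}

The Satake parameter of a spherical unitary representation is a union of strings.
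Strings can be deformed into complementary series, but only in pairs.
A string which fills more than half of the parameter has no partner, so it is rigid.
If Theorem \ref{t:decay} fails, then such a long string occurs in the spectrum of $\pi$, and we argue as follows.
\begin{itemize}
\item
Along a suitable singular element $a$, the long string produces matrix coefficients with purely exponential decay.
This remains true when the spectrum is continuous.
\item
For a positive function $f$, the rescaled translates $\pi(a^{\pm t})f$ then converge to measures $\mu^\pm$.
They are square-integrable after averaging over $K$.
They are also invariant under a copy of $\SL_2(F)$, because the first two entries of the parameter belong to the same string.
\item
Combining $\mu^+$ and $\mu^-$ gives a \emph{finite} measure of Bowen--Margulis--Sullivan type.
Its finiteness forces a product structure on $\mu^+$.
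The invariance under $\SL_2(F)$ and the Zariski density of $\Gamma$ then show that $\mu^+$ is a Haar measure in the transverse directions, and so the volume is finite.
\end{itemize}

\subsection{Related work}

The closest earlier result is due to Fr\k{a}czyk--Lee \cite{fl}.
They showed that a Zariski dense discrete subgroup of a real simple group of higher rank is a lattice if it admits a finite Bowen--Margulis--Sullivan measure.
Our last step follows their strategy, which rests on the high entropy method of Einsiedler--Katok \cite{ek}.
In particular, Lemma \ref{l:product} is an instance of the product structure found in \cite{ek,lindenstrauss}.
We prove what we need directly, so that no measure classification theorem is required in positive characteristic.
The new ingredient is the construction of the finite measure, with its extra invariance, from a representation of low rank.

For real groups, the relation between growth and the spectrum is studied in \cite{eflo,lww,wz}, and the last two papers prove temperedness under conditions on the limit cone.
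In the other direction, Fr\k{a}czyk--Oh \cite{fo} constructed Zariski dense subgroups of $\SO(n,2)$ whose growth comes close to the bound given by property (T).

\subsection*{Notation}

We write $\varpi$ for a uniformizer of $F$ and $q$ for the order of the residue field.
The symplectic and quadratic forms are the standard antidiagonal ones over $\OO$.
Thus the diagonal matrices in $G$ form a maximal torus $T$, and the upper triangular matrices form a Borel subgroup with unipotent radical $N_B$.
Let $W$ be the Weyl group and $\rho$ half the sum of the positive roots.
The Haar measure of $G$ gives $K$ volume $1$.

For $g\in G$, we define a cocharacter $H(g)$ and a dominant cocharacter $\kappa(g)$ of $T$ by
\[
 g\in K\cdot H(g)(\varpi^{-1})\cdot N_B,\qquad g\in K\cdot\kappa(g)(\varpi^{-1})\cdot K.
\]
Then $\deg g\asymp q^{2\langle\rho,\kappa(g)\rangle}$.

Throughout, $\Gamma$ is a Zariski dense discrete subgroup of $G$ and $Y=\Gamma\backslash G$.
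We identify functions and Radon measures on $Y$ with left $\Gamma$-invariant ones on $G$.

\section{\textbf{Some results on the spherical unitary dual}}

This section collects what we need about spherical representations, and reduces the main theorems to a statement about long strings.

\subsection{Spherical functions}

For $\lambda\in X^*(T)\otimes\C$, put
\[
 \varphi_\lambda(g)=\int_Kq^{\langle\lambda-\rho,H(gk)\rangle}\,dk.
\]
This function is unchanged when $\lambda$ is moved by $W$, and we always take $\Re\lambda$ to be dominant.
We use the standard estimate (see \cite{macdonald})
\begin{equation}
\label{eq:bound}
 |\varphi_\lambda(g)|\le q^{\langle\Re\lambda,\kappa(g)\rangle}\varphi_0(g)
 \le C(1+\|\kappa(g)\|)^{C}q^{\langle\Re\lambda-\rho,\kappa(g)\rangle},
\end{equation}
where $C$ depends only on $G$.

The spherical Hecke algebra acts on $L^2(Y)^K$ by commuting normal operators.
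Let $\Sigma$ be the support of the associated projection-valued measure.
It is a set of parameters of irreducible unitary spherical representations.
For $f,h\in L^2(Y)^K$ we have
\begin{equation}
\label{eq:spectral}
 \langle\pi(g)f,h\rangle=\int_\Sigma\varphi_\lambda(g)\,dE_{f,h}(\lambda),
\end{equation}
where $E_{f,h}$ is a complex measure of total variation at most $\|f\|\|h\|$.

\subsection{Strings}

Let $n$ be the dimension of the standard representation on the dual side.
Thus $n=d$ for $\SL_d$ and for even $\SO_d$, $n=d+1$ for $\Sp_d$, and $n=d-1$ for odd $\SO_d$.
We write the eigenvalues of the Satake parameter of $\lambda$ as $q^{\lambda_1},\dots,q^{\lambda_n}$, where
\[
 \Re\lambda_1\ge\dots\ge\Re\lambda_n,\qquad \sum_i\Re\lambda_i=0.
\]
For $\SL_d$ they are defined up to a common factor of absolute value $1$.
For the other groups, the first $\lfloor d/2\rfloor$ of the $\lambda_i$ are the usual coordinates of $\lambda$, up to the sign of the last one for even $\SO_d$.

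A \emph{string} of length $m$, shift $\sigma\in\mathbb{R}$ and phase $\chi\in\C$, $|\chi|=1$, is the $m$-tuple
\[
 \chi q^\sigma\cdot\big(q^{\frac{m-1}2},q^{\frac{m-3}2},\dots,q^{-\frac{m-1}2}\big).
\]
We need only the following part of the classification of the spherical unitary dual.

\begin{thm}[Tadi\'c \cite{tadic}; Barbasch--Moy \cite{bm}, Mui\'c--Tadi\'c \cite{mt}]
\label{t:dual}
The eigenvalues of the Satake parameter of an irreducible unitary spherical representation of $G$ can be partitioned into strings with the following properties.
\begin{itemize}
\item Every shift satisfies $|\sigma|<\frac12$ if $G=\SL_d(F)$, and $|\sigma|<1$ otherwise.
\item The strings with $\sigma\ne0$ occur in pairs with equal lengths and opposite shifts.
\item If $G\ne\SL_d(F)$, the strings with $\chi^2\ne1$ occur in pairs with equal lengths.
\end{itemize}
\end{thm}

The references treat $\GL_d$ in place of $\SL_d$, and \cite{mt} treats the full even orthogonal group.
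This makes no difference, since every irreducible unitary spherical representation of the smaller group occurs in the restriction of one of the larger group.

Let $m$ be the greatest length of a string which occurs in such a partition for some $\lambda\in\Sigma$.
Let $\Sigma_\tp$ be the set of $\lambda\in\Sigma$ which admit such a partition with a string of length $m$.
Put
\[
 m_0=
 \begin{cases}
  \frac n2+2 & \text{if $G=\SL_d(F)$;}\\
  \frac n2+4 & \text{otherwise.}
 \end{cases}
\]
The key result of this paper is:

\begin{prop}
\label{p:key}
If $m\ge m_0$, then $\Gamma$ is a lattice.
\end{prop}

Its proof occupies \S\S\ref{s:asymp}--\ref{s:rigid}.

\subsection{Two combinatorial lemmas}

Write $\rho_j=(\frac{j-1}2,\dots,-\frac{j-1}2)$.
For $|\sigma|\le\frac12$, the vector $(\rho_j+\sigma,\rho_j-\sigma)$ is a convex combination of two permutations of $(\rho_{j+1},\rho_{j-1})$.
So for $\SL_d$, when we bound the sums $\Re(\lambda_1+\dots+\lambda_i)$ from above, we may replace each pair of shifted strings of length $j$ by two unshifted strings of lengths $j+1$ and $j-1$.
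The new lengths are at most $\frac n2+1$.
We call this \emph{straightening}.

\begin{lem}
\label{l:short}
Assume that $m<m_0$, and that $d>20$ if $G\ne\SL_d(F)$.
Then for every $\lambda\in\Sigma$, the vector $\Re\lambda$ lies in the convex hull of $(\frac12+2\eta)W\rho$.
\end{lem}

\begin{proof}
Let $m_1+\dots+m_p=n$ with $1\le m_i\le M$.
The sum of any $j$ entries of $(\rho_{m_1},\dots,\rho_{m_p})$ is at most $\frac12\sum_ij_i(m_i-j_i)$, where $j_i$ of the entries come from $\rho_{m_i}$.
By the concavity of $x(1-x)$,
\begin{equation}
\label{eq:concave}
 \frac12\sum_ij_i(m_i-j_i)\le\frac M2\sum_im_i\cdot\frac{j_i}{m_i}\Big(1-\frac{j_i}{m_i}\Big)\le\frac Mn\cdot\frac{j(n-j)}2.
\end{equation}
For $\SL_d$, we straighten and take $M=\frac{n+3}2$.
The sum of the first $j$ coordinates of $\rho$ is $\frac12j(n-j)$, so the assertion follows.

For the other groups, we take $M=\frac{n+7}2$ and $j\le\frac n2$.
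The shifts contribute at most $j\le\frac4n\cdot\frac12j(n-j)$.
Hence
\[
 \Re(\lambda_1+\dots+\lambda_j)\le\frac{n+15}{2n}\cdot\frac{j(n-j)}2.
\]
The orbit $W\rho$ is stable under all signed permutations, so it suffices to compare these sums with those of $\rho$.
For $\Sp_d$ and odd $\SO_d$, the $j$-th sum of $\rho$ is $\frac12j(n-j)$, and $\frac{n+15}{2n}\le\frac12+\frac{10}d$.
For even $\SO_d$, it is $\frac12j(n-1-j)\ge\frac{n-2}n\cdot\frac12j(n-j)$, and $\frac{n+15}{2(n-2)}\le\frac12+\frac{10}d$.
\end{proof}

\begin{lem}
\label{l:long}
Assume that $m\ge m_0$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item
If $\lambda\in\Sigma_\tp$, then its string of length $m$ has shift $0$, and its phase satisfies $\chi^2=1$ if $G\ne\SL_d(F)$.
All exponents $\lambda_i$ outside this string satisfy $|\Re\lambda_i|\le\frac{m-5}2$.
In particular, $\Re(\lambda_1+\lambda_2)=m-2$.
\item
If $\lambda\in\Sigma\smallsetminus\Sigma_\tp$, then $\Re(\lambda_1+\lambda_2)\le m-3$.
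\end{enumerate}
\end{lem}

\begin{proof}
(i) Since $m>\frac n2$, the string has no partner, which gives the first assertion.
The other strings have total length $n-m$.
Their exponents have real part of absolute value at most $\frac{n-m-1}2$ for $\SL_d$ (by straightening), and at most $\frac{n-m+1}2$ otherwise.
In both cases this is at most $\frac{m-5}2$.

(ii) All strings of $\lambda$ have length at most $m-1$.
For $\SL_d$ this remains true after straightening.
Two exponents from one string then have sum at most $m-3$, and two from different strings have sum at most $\frac n2-1\le m-3$.
For the other groups, two exponents from one unshifted string have sum at most $m-3$.
Two from one shifted string have sum less than $\frac n2$, and two from different strings have sum less than $\frac n2+1\le m-3$.
\end{proof}

\section{\textbf{Asymptotics of spherical functions}}
\label{s:asymp}

From now until the end of \S\ref{s:rigid}, we assume that $m\ge m_0$.
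We first compute the leading term of the spherical functions in one singular direction.

\subsection{A parabolic subgroup}

Let $v$ be the cocharacter $x\mapsto\diag(x,x,1,\dots,1,x^{-1},x^{-1})$ and put $a=v(\varpi^{-1})$.
We write matrices in blocks of sizes $2$, $d-4$, $2$.
Let $Z$ be the block diagonal subgroup of $G$, which is the centralizer of $a$.
Let $N$ and $U$ be the block upper and block lower unipotent subgroups, and put $P=ZN$.
As $t\to\infty$, conjugation by $a^t$ contracts $U$, and conjugation by $a^{-t}$ contracts $N$.
Put
\[
 L=\{\diag(g_1,1_{d-4},g_2)\in G\mid g_1,g_2\in\SL_2(F)\}.
\]
This is a normal subgroup of $Z$.
It is isomorphic to $\SL_2(F)\times\SL_2(F)$ if $G=\SL_d(F)$, and to $\SL_2(F)$ otherwise.

The real parts of the $\lambda_i$ are symmetric about $0$.
Lemma \ref{l:long} therefore has the following consequences.
\begin{enumerate}[label=(A\arabic*)]
\item\label{A1}
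For $\lambda\in\Sigma_\tp$, the number $r=q^{\langle\rho-\lambda,v\rangle}$ is real, positive and independent of $\lambda$.
Indeed, the phase cancels for $\SL_d$, and enters only through $\chi^2=1$ otherwise.
For $\lambda\in\Sigma\smallsetminus\Sigma_\tp$ we have $r\,q^{\langle\Re\lambda-\rho,v\rangle}\le q^{-1}$.
\item\label{A2}
For $\lambda\in\Sigma_\tp$, we have $q^{\langle\lambda-\rho,\alpha^\vee\rangle}=1$ for each simple root $\alpha$ of $L$, and $\langle\Re\lambda,\alpha^\vee\rangle=1$ for each simple root $\alpha$ which occurs in $N$.
\item\label{A3}
The set $\Sigma_\tp$ is nonempty and open in $\Sigma$, so its spectral projection is nonzero.
\end{enumerate}

\subsection{The leading term}

The next lemma is a form of Harish-Chandra's limit formula.
We give the proof because we need uniformity in $\lambda$.

\begin{lem}
\label{l:limit}
Let $g\in G$.
Then $r^t\varphi_\lambda(ga^t)$ is bounded uniformly in $t\in\Z_{\ge0}$ and $\lambda\in\Sigma$, and the limit
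\[
 \Phi_\lambda(g)=\lim_{t\to\infty}r^t\varphi_\lambda(ga^t)
\]
exists.
If $\lambda\notin\Sigma_\tp$, then $\Phi_\lambda=0$.
If $\lambda\in\Sigma_\tp$, then $\Phi_\lambda(1)\ne0$ and $\Phi_\lambda$ is right $L$-invariant.
\end{lem}

\begin{proof}
For $\lambda\notin\Sigma_\tp$, this follows from \eqref{eq:bound} and \ref{A1}.
Let $\lambda\in\Sigma_\tp$.
Let $U_Z$ be the group of lower triangular unipotent elements of $Z$, and write $u_t=a^tua^{-t}$ for $u\in U$.
We replace the integral over $K$ by an integral over the lower triangular unipotent group $UU_Z$ in the usual way.
For suitable Haar measures, this gives
\begin{equation}
\label{eq:integral}
 r^t\varphi_\lambda(ga^t)=\int_{U_Z}\int_Uq^{\langle\lambda-\rho,H(gu_ty)\rangle-\langle\lambda+\rho,H(uy)\rangle}\,du\,dy.
\end{equation}

Let $\omega$ be a fundamental weight.
A positive multiple of $\langle\omega,H(x)\rangle$ is equal to $\log_q\|xe\|$.
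Here $e$ is a highest weight vector in a representation defined over $\OO$, and the norm is the supremum norm in an integral basis of weight vectors.
For $y\in U_Z$, the vector $ye$ lies in the top weight space of $v$.
The vector $uye$ is the sum of $ye$ and components of lower weight, and replacing $u$ by $u_t$ shrinks the latter.
Hence
\begin{equation}
\label{eq:sandwich}
 \langle\omega,H(y)\rangle\le\langle\omega,H(u_ty)\rangle\le\langle\omega,H(uy)\rangle
\end{equation}
for $t\ge0$.

Let $\lambda^*$ be the sum of the fundamental weights attached to the simple roots in $N$.
Then $\rho-\lambda^*$ is dominant, and so is $\Re\lambda-\lambda^*$ by \ref{A2}.
Also, $H(gx)-H(x)$ is bounded in terms of $g$, and $\Re\lambda$ is bounded on $\Sigma$.
By \eqref{eq:sandwich}, the absolute value of the integrand in \eqref{eq:integral} is therefore at most
\begin{equation}
\label{eq:majorant}
 C_g\,q^{\langle\lambda^*-\rho,H(y)\rangle-\langle\lambda^*+\rho,H(uy)\rangle},
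\end{equation}
with $C_g$ independent of $t$ and $\lambda$.

Suppose that $\xi\in X^*(T)\otimes\C$ satisfies $\langle\Re\xi,\alpha^\vee\rangle>0$ for all roots $\alpha$ in $N$.
The Iwasawa decomposition of $y$ in $Z$ and the Gindikin--Karpelevich formula (see \cite{casselman}) give the absolutely convergent integral
\[
 \int_Uq^{-\langle\xi+\rho,H(uy)\rangle}\,du=c(\xi)\,q^{-\langle\xi+\rho,H(y)\rangle},\qquad
 c(\xi)=c_0\prod_{\alpha\text{ in }N}\frac{1-q^{-1-\langle\xi,\alpha^\vee\rangle}}{1-q^{-\langle\xi,\alpha^\vee\rangle}}\ne0,
\]
where $c_0>0$.
Moreover, $I=\int_{U_Z}q^{-2\langle\rho,H(y)\rangle}\,dy$ is finite.
Taking $\xi=\lambda^*$, we see that \eqref{eq:majorant} is integrable.
This proves the uniform bound, and dominated convergence gives
\[
 \Phi_\lambda(g)=c(\lambda)\int_{U_Z}q^{\langle\lambda-\rho,H(gy)\rangle-\langle\lambda+\rho,H(y)\rangle}\,dy.
\]
In particular, $\Phi_\lambda(1)=c(\lambda)I\ne0$.

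Finally, for $x\in G$ and $l\in L$, the difference $H(xl)-H(x)$ is an integral combination of the simple coroots of $L$.
By \ref{A2}, the function $x\mapsto q^{\langle\lambda-\rho,H(x)\rangle}$ is right $L$-invariant.
Since $U_Z$ normalizes $L$, the same is true of $\Phi_\lambda$.
\end{proof}

\section{\textbf{Construction of a finite measure}}

We now use the positivity of $\pi$ to turn Lemma \ref{l:limit} into a statement about measures on $Y$.

\subsection{The limit measures}

Put $Q=L(Z\cap K)N$.
This is a unimodular open subgroup of $P$.
It contains $P\cap K$ and is normalized by $a$.

\begin{prop}
\label{p:mu}
There are a nonzero left $\Gamma$-invariant Radon measure $\mu^+$ on $G$ and a function $f_\infty\in L^2(Y)^K$ with the following properties.
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\mu^+(gK)=f_\infty(g)$ for all $g\in G$.
\item $\mu^+$ is right $Q$-invariant, and right translation by $a$ multiplies it by a constant.
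\item The support of $\mu^+$ is right $P$-invariant.
\end{enumerate}
\end{prop}

\begin{proof}
Let $f\in L^2(Y)^K$ be nonnegative.
By \eqref{eq:spectral} and Lemma \ref{l:limit}, for $h\in L^2(Y)^K$ and $g\in G$ we have
\begin{equation}
\label{eq:pairing}
 r^t|\langle\pi(a^t)f,h\rangle|\le C\|f\|\|h\|,\qquad
 \lim_{t\to\infty}r^t\langle\pi(a^t)f,\pi(g)h\rangle=\int_{\Sigma_\tp}\Phi_\lambda(g^{-1})\,dE_{f,h}(\lambda).
\end{equation}
Let $K'$ be an open subgroup of $K$ and let $\psi\in L^2(Y)^{K'}$.
Then $|\psi|$ is bounded by the $K$-invariant function $\sum_{k\in K/K'}\pi(k)|\psi|$.
Hence
\begin{equation}
\label{eq:smooth}
 r^t|\langle\pi(a^t)f,\psi\rangle|\le C[K:K']\,\|f\|\|\psi\|.
\end{equation}

Let $\mathcal V$ be the linear span of the vectors $\pi(g)h$.
The left side of \eqref{eq:smooth} vanishes if $\psi$ is orthogonal to $\mathcal V$.
Also, $\mathcal V^{K'}$ is dense in the space of $K'$-fixed vectors of the closure of $\mathcal V$.
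It follows from \eqref{eq:pairing} and \eqref{eq:smooth} that
\[
 \mu_f(\psi)=\lim_{t\to\infty}r^t\int_Yf(ya^t)\psi(y)\,dy
\]
exists for every smooth vector $\psi$, and is continuous in $f$ and in $\psi\in L^2(Y)^{K'}$.
This functional is positive, so it defines a Radon measure $\mu_f$ on $Y$.

By \eqref{eq:pairing} and Lemma \ref{l:limit}, we have $\mu_f(\pi(l)\psi)=\mu_f(\psi)$ for $l\in L$ and $\psi\in\mathcal V$.
By the same density argument, $\mu_f$ is $L$-invariant.
Each element of $(Z\cap K)N$ fixes $\pi(a^t)f$ for large $t$, so $\mu_f$ is $Q$-invariant.
Replacing $t$ by $t+1$ in the definition shows that translation by $a$ multiplies $\mu_f$ by a constant.
This gives (ii) for every $\mu_f$.

Let $J$ be the bounded operator on $L^2(Y)^K$ given by the spectral multiplier $\Phi_\lambda(1)$.
Then $\mu_f(h)=\int_YJf\cdot h\,dy$ for $h\in L^2(Y)^K$.
This gives (i) with $f_\infty=Jf$.
By \ref{A3} and Lemma \ref{l:limit}, we have $J\ne0$.

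Now choose $f$ to be strictly positive everywhere, and put $\mu^+=\mu_f$.
Let $h\in L^2(Y)^K$ be nonnegative and put $h_j=\min(h,jf)$.
Then $\mu_{h_j}\le j\mu^+$, and $h_j\to h$ in $L^2(Y)$.
Hence
\[
 \supp\mu_h\subset\supp\mu^+.
\]
Since $J\ne0$, this shows that $\mu^+\ne0$.
For $z\in Z$, the smooth vector $\pi(z)f$ is bounded by some such $h$.
Since $z$ commutes with $a$, the corresponding translate of $\mu^+$ is bounded by $\mu_h$.
So $\supp\mu^+$ is right $Z$-invariant, and (iii) follows.
\end{proof}

Choose $w\in K$ which normalizes $L$ and satisfies $waw^{-1}=a^{-1}$.
Let $\mu^-$ be the right translate of $\mu^+$ by $w$.
Then $\mu^-$ is right $LU$-invariant, right translation by $a$ multiplies it by a constant, and $\mu^-(gK)=f_\infty(g)$.
Put
\[
 \Lambda^\pm=\supp\mu^\pm,\qquad\Omega=\Lambda^+\cap\Lambda^-.
\]
The set $\Omega$ is left $\Gamma$-invariant and right $Z$-invariant.

\subsection{Transverse measures}

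The multiplication map $U\times P\to G$ is an open embedding with dense image.
For $g\in G$, we define a Radon measure $\nu_g$ on $U$ by
\[
 \nu_g(S)=\mu^+\big(gS(P\cap K)\big).
\]

\begin{lem}
\label{l:nu}
Let $g\in G$ and let $S\subset U$ be compact and open.
\begin{enumerate}[label=\textup{(\roman*)}]
\item The function $g\mapsto\nu_g(S)$ is left $\Gamma$-invariant and locally constant.
\item There is a constant $c>0$ such that for all $u\in U$ and $l\in L$,
\[
 \nu_{gu}(S)=\nu_g(uS),\qquad\nu_{gl}(S)=\nu_g(lSl^{-1}),\qquad\nu_{ga}(S)=c\,\nu_g(aSa^{-1}).
\]
\item The support of $\nu_g$ is $\{u\in U\mid gu\in\Lambda^+\}$, and it is Zariski dense in $U$.
\end{enumerate}
\end{lem}

\begin{proof}
The set $S(P\cap K)$ is compact and open in $G$, so it is left invariant under an open subgroup.
This gives (i).

The first formula in (ii) is clear.
For a compact open set $S'\subset U$, the measure $D\mapsto\mu^+(gS'D)$ on $Q$ is right invariant, so it is a multiple of the Haar measure.
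In particular, it gives the same mass to $l(P\cap K)$ and to $P\cap K$.
Taking $S'=lSl^{-1}$ gives the second formula.
The third follows in the same way from
\[
 gaS(P\cap K)=g\cdot aSa^{-1}\cdot a(P\cap K)a^{-1}\cdot a.
\]

The description of the support follows from the right $P$-invariance of $\Lambda^+$.
The set $g^{-1}\Lambda^+$ contains a two-sided translate of $\Gamma$, so it is Zariski dense in $G$.
Its intersection with the open cell $UP$ is $(\supp\nu_g)P$.
Hence $\supp\nu_g$ is Zariski dense in $U$.
\end{proof}

Since $\Lambda^-$ is right $U$-invariant, Lemma \ref{l:nu}(iii) shows that $\Omega$ is nonempty.
It also shows that
\begin{equation}
\label{eq:Omega}
 1\in\supp\nu_g\quad\text{and}\quad g\cdot\supp\nu_g\subset\Omega\qquad\text{for all $g\in\Omega$.}
\end{equation}

\subsection{The finite measure}

We normalize the Haar measure $du$ on $U$ so that $U\cap K$ has volume $1$.
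Let $\bar\mu^-$ be the measure on $G/U$ obtained by dividing $\mu^-$ by $du$.
For a locally constant function $\psi$ on $G$ with compact support, put
\begin{equation}
\label{eq:beta}
 \beta(\psi)=\int_{G/U}\int_U\psi(gu)\,d\nu_g(u)\,d\bar\mu^-(gU).
\end{equation}
By Lemma \ref{l:nu}, the inner integral is a well-defined locally constant function on $G/U$ with compact support.
So $\beta$ is a left $\Gamma$-invariant Radon measure on $G$, and its support is $\Omega$.

\begin{prop}
\label{p:beta}
The measure induced by $\beta$ on $Y$ is finite and nonzero.
It is right invariant under $L$ and under $a$.
\end{prop}

\begin{proof}
It is nonzero because $\Omega$ is nonempty.
If $\psi\ge0$ is right $K$-invariant, then
\[
 \int_U\psi(gu)\,d\nu_g(u)=\int_U\psi(gu)\,\nu_{gu}(U\cap K)\,du.
\]
We also have
\begin{equation}
\label{eq:dominated}
 \nu_g(U\cap K)\le\mu^+(gK)=f_\infty(g).
\end{equation}
Hence
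\[
 \beta(\psi)\le\int_G\psi f_\infty\,d\mu^-=\int_G\psi f_\infty^2\,dg,
\]
and so the total mass on $Y$ is at most $\|f_\infty\|^2$.

The group $L$ preserves $\mu^-$ and $du$, so it preserves $\beta$ by Lemma \ref{l:nu}(ii).
In the same way, translation by $a$ multiplies $\beta$ by a constant.
This constant is $1$, since the total mass on $Y$ is finite and nonzero.
\end{proof}

\section{\textbf{Rigidity of the transverse measures}}
\label{s:rigid}

In this section we show that every $\nu_g$ is a Haar measure, and deduce Proposition \ref{p:key}.

\subsection{A product structure}

Put
\[
 b=\diag(\varpi^{-2},1,\dots,1,\varpi^2).
\]
Then $b\in aL$, so $b$ preserves $\beta$.
Let $U_0$ be the centralizer of $b$ in $U$.
Let $p:U\to U_0$ be the homomorphism which sets the off-diagonal entries in the first column and the last row equal to zero, and let $U_1$ be its kernel.
Then $U=U_1\rtimes U_0$, and conjugation by $b^t$ contracts $U_1$ as $t\to\infty$.

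\begin{lem}
\label{l:product}
For $g\in\Omega$, there are Radon measures $\tau_g$ on $U_1$ and $\zeta_g$ on $U_0$ such that $\nu_g$ is the image of $\tau_g\otimes\zeta_g$ under $(u_1,u_0)\mapsto u_1u_0$.
\end{lem}

\begin{proof}
Fix $j\ge0$, and for $t\in\Z$ put
\[
 R=a^{-j}(U_0\cap K)a^j,\qquad O_t=b^ta^{-j}(U_1\cap K)a^jb^{-t}.
\]
The group $R$ normalizes each $O_t$.
The groups $O_t$ shrink to $\{1\}$ as $t\to\infty$ and exhaust $U_1$ as $t\to-\infty$.
For a compact open set $S\subset R$ and $g\in\Omega$, put
\[
 \theta_S(g)=\frac{\nu_g(O_0S)}{\nu_g(O_0R)}.
\]
The denominator is positive by \eqref{eq:Omega}.
So $\theta_S$ is a continuous left $\Gamma$-invariant function $\Omega\to[0,1]$.
If $g\in G$, $u\in U$ and $gu\in\Omega$, then Lemma \ref{l:nu}(ii) gives
\begin{equation}
\label{eq:martingale}
 \theta_S(gub^t)=\frac{\nu_g(uO_tS)}{\nu_g(uO_tR)}
 =\frac{\nu_g\big(uO_tR\cap p^{-1}(p(u)S)\big)}{\nu_g(uO_tR)}.
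\end{equation}

Fix $g\in\Lambda^-$.
As $t$ increases, the cosets $uO_tR$ form a refining sequence of partitions of $U$.
The compact open set $p(u)S$ takes only countably many values.
By the martingale convergence theorem, \eqref{eq:martingale} therefore converges as $t\to\infty$ for $\nu_g$-almost all $u$.
In view of \eqref{eq:beta}, the sequence $\theta_S(yb^t)$ converges for $\beta$-almost all $y\in Y$.
Since $\beta$ is finite and $b$-invariant, dominated convergence gives
\[
 \int_Y|\theta_S(yb)-\theta_S(y)|\,d\beta(y)=\int_Y|\theta_S(yb^{t+1})-\theta_S(yb^t)|\,d\beta(y)\longrightarrow0.
\]
Since $\theta_S$ is continuous and $\supp\beta=\Omega$, it follows that $\theta_S$ is right $b$-invariant on all of $\Omega$.

Now let $g\in\Omega$, let $u\in U_1R\cap\supp\nu_g$, and let $S'\subset R$ be compact and open.
We apply \eqref{eq:martingale} with $S=p(u)^{-1}S'$.
Its value does not depend on $t\in\Z$.
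For very negative $t$ we have $uO_tR=O_tR$, so this value is $\theta_{S'}(gb^t)=\theta_{S'}(g)$.
Thus
\[
 \nu_g(u_1O_tS')=\theta_{S'}(g)\,\nu_g(u_1O_tR)
\]
for all $u_1\in U_1$ and $t\in\Z$; if the coset $u_1O_tR$ misses the support, both sides vanish.
Hence the restriction of $\nu_g$ to $U_1\times R$ is a nonzero product measure.
The groups $R$ exhaust $U_0$ as $j\to\infty$, and the lemma follows.
\end{proof}

\subsection{Invariance}

We now compare the product structures at $g$ and at $gl$ for $l\in L$.

\begin{lem}
\label{l:haar}
For $g\in\Omega$, the measure $\nu_g$ is a Haar measure on $U$.
\end{lem}

\begin{proof}
Let
\[
 l=\diag\left(\begin{pmatrix}1&s\\0&1\end{pmatrix},1_{d-4},\begin{pmatrix}1&s'\\0&1\end{pmatrix}\right)\in L.
\]
Here $s,s'\in F$ are arbitrary if $G=\SL_d(F)$; otherwise $s$ is arbitrary and determines $s'$.
The element $l$ centralizes $U_0$.
Put $p_l(u)=p(l^{-1}ul)$, so that $p_l(u_1u_0)=p_l(u_1)u_0$.

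We disintegrate $\nu_g$ along the cosets $u_1U_0$.
By Lemma \ref{l:product} at $g$, the conditional measures are proportional to $\zeta_g$ in the coordinate $u_0$.
By Lemma \ref{l:product} at $gl\in\Omega$ and Lemma \ref{l:nu}(ii), they are proportional to $\zeta_{gl}$ in the coordinate $p_l(u_1)u_0$.
So for $\tau_g$-almost all $u_1$, the left translate of $\zeta_g$ by $p_l(u_1)$ is proportional to $\zeta_{gl}$.
This is a closed condition on $u_1$, so it holds on $\supp\tau_g$.
By \eqref{eq:Omega}, this support contains $1$.
Hence left translation by $p_l(u_1)$ multiplies $\zeta_g$ by a constant, for every $u_1\in\supp\tau_g$.
The constant is $1$, because $p_l(u_1)$ lies in a compact open subgroup of $U_0$ of positive $\zeta_g$-measure.

We claim that these elements $p_l(u_1)$ generate $U_0$.
Write $u\in U$ as
\[
 u=\begin{pmatrix}1_2&0&0\\x&1_{d-4}&0\\ *&y&1_2\end{pmatrix}.
\]
Let $x_1,x_2$ be the columns of $x$, and $y_1,y_2$ the rows of $y$.
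These are homomorphisms from $U$ to $F^{d-4}$.
The maps $x_1,y_2$ vanish on $U_0$, and $x_2,y_1$ vanish on $U_1$.
For $u_1\in U_1$ we have
\[
 x_2(p_l(u_1))=s\,x_1(u_1),\qquad y_1(p_l(u_1))=-s'y_2(u_1).
\]
By Lemma \ref{l:nu}(iii), the vectors $x_1(u_1)$ with $u_1\in\supp\tau_g$ span $F^{d-4}$ over $F$, and so do the vectors $y_2(u_1)$.

For $\SL_d$, the group $U_0$ is a Heisenberg group with abelianization map $(x_2,y_1)$, and we take $s'=0$ and $s=0$ in turn.
For $\Sp_d$, it is a Heisenberg group with abelianization map $x_2$, since the characteristic is not $2$.
For $\SO_d$, the map $x_2$ is an isomorphism from $U_0$ onto $F^{d-4}$.
In each case the elements $p_l(u_1)$ generate the abelianization of the nilpotent group $U_0$, and the claim follows.

Thus $\zeta_g$ is a Haar measure, and $\nu_g$ is right $U_0$-invariant.
Applying this to $gl$ for all $l\in L$, we see that $\nu_g$ is right invariant under all the groups $lU_0l^{-1}$.
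These groups generate $U$, since they generate its abelianization, which is given by $(x,y)$ for $\SL_d$ and by $x$ otherwise.
\end{proof}

\subsection{Proof of Proposition \ref{p:key}}

Choose $g\in\Omega$.
By Lemmas \ref{l:haar} and \ref{l:nu}(iii), the closed set $\Lambda^+$ contains $gUP$.
Hence $\Lambda^+=G$, and so $\Omega=G$.
By Lemma \ref{l:haar} again, $\nu_g$ is a Haar measure for every $g\in G$.
The function
\[
 \phi(g)=\nu_g(U\cap K)
\]
on $Y$ is therefore strictly positive and right $U$-invariant.
It belongs to $L^2(Y)$ by \eqref{eq:dominated}.

By the Howe--Moore theorem \cite{hm}, a $U$-invariant vector in a unitary representation of $G$ is invariant under the subgroup $G^+$ generated by the root subgroups.
This subgroup is open and has finite index in $G$.
So $\phi$ takes only finitely many values, all of them positive.
Since $\phi$ is square-integrable, $Y$ has finite volume.
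\qed

\section{\textbf{Proofs of the main results}}

\begin{proof}[Proof of Theorem \ref{t:decay}]
The assertion is trivial if $\eta\ge\frac14$, so we may assume that $d>20$ if $G\ne\SL_d(F)$.
Since $\Gamma$ is not a lattice, Proposition \ref{p:key} gives $m<m_0$.
By Lemma \ref{l:short},
\[
 \langle\Re\lambda-\rho,\kappa(g)\rangle\le\big(-\tfrac14+\eta\big)\cdot2\langle\rho,\kappa(g)\rangle
\]
for all $\lambda\in\Sigma$ and $g\in G$.
The theorem now follows from \eqref{eq:bound} and \eqref{eq:spectral}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:growth}]
Let $f\in L^2(Y)^K$ be the sum over $\gamma\in\Gamma$ of the characteristic functions of $\gamma K$.
Unfolding gives $\langle\pi(g)f,f\rangle=\int_Kf(kg)\,dk$, and hence
\begin{equation}
\label{eq:unfold}
 \sum_{\gamma\in\Gamma}(\deg\gamma)^{-s}=\int_G\langle\pi(g)f,f\rangle(\deg g)^{-s}\,dg.
\end{equation}
The integral $\int_G(\deg g)^{-s'}\,dg$ converges for $s'>1$.
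By Theorem \ref{t:decay}, the right side of \eqref{eq:unfold} is therefore finite for $s>\frac34+\eta$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:nori}]
Let $\Gamma'\subset\Gamma$ be a lattice in $G'=\SL_e(F)$.
The identity \eqref{eq:unfold} also holds for the pair $(\Gamma',G')$, with the degree still computed in $G=\SL_d(F)$.
By the Howe--Moore theorem, the matrix coefficient in that identity tends to a positive constant at infinity.
So the series over $\Gamma'$ diverges whenever $\int_{G'}(\deg g)^{-s}\,dg$ does.

Consider the $\SL_e(\OO)$-double coset of $\diag(\varpi^{-t},1,\dots,1,\varpi^t)$ in $G'$.
Its volume in $G'$ is comparable to $q^{2(e-1)t}$, and its elements have degree comparable to $q^{2(d-1)t}$ in $G$.
Hence
\[
 \delta(\Gamma)\ge\frac{e-1}{d-1}\ge\frac{3d}{4(d-1)}>\frac34+\frac3{4d},
\]
and $\Gamma$ is a lattice by Theorem \ref{t:growth}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:thin}]
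Take $F=\F_q((x^{-1}))$.
Then $\Gamma$ is a Zariski dense discrete subgroup of $\SL_d(F)$ of infinite covolume.
If the entries of $\gamma$ have degree at most $D$, then the coordinates of $\kappa(\gamma)$ are at most $D$ and have sum $0$.
Hence $2\langle\rho,\kappa(\gamma)\rangle\le d(d-1)D$.
By Theorem \ref{t:growth}, the number of such $\gamma\in\Gamma$ is $O(q^{sd(d-1)D})$ for every $s>\frac{3(d+1)}{4d}$.
\end{proof}

\end{document}
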